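\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tc}{T_{\mathrm{cyl}}}

\begin{document}
\title{Minimal Heegaard surfaces in arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Riemannian metric on the lens space $L(p,1)$, $p\geq 3$, admits at least three embedded minimal tori. This count is optimal, and was previously known for positive Ricci curvature. We also prove that every Riemannian three-torus contains at least four embedded minimal surfaces of genus three, and that every Riemannian Poincar\'e sphere contains at least four of genus two. No assumption on curvature or genericity is made. The proofs combine Lusternik--Schnirelmann theory with mean curvature flow through cylindrical singularities.
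\end{abstract}
\maketitle

\section{Introduction}

Every Riemannian two-sphere contains three simple closed geodesics. This is the theorem of Lusternik--Schnirelmann \cite{LS}, for which Grayson gave a proof by curve shortening flow \cite{Grayson}. The corresponding problem in dimension three asks how many embedded minimal surfaces of a given genus are forced by the topology alone. For spheres in $S^3$, Yau conjectured that the answer is four. Wang--Zhou proved this for metrics that are bumpy or have positive Ricci curvature \cite{WangZhou}, and proofs for all metrics have just been announced in \cite{Four,Yau89}, the second one by mean curvature flow.\\

For tori, White found one minimal torus in $S^3$ \cite{White_torus}, which was improved to four by Li--Wang \cite{LiWang} and to five by Chu--Li \cite{ChuLi} (see also \cite{CLW} for higher genus). Ketover obtained the optimal count of three minimal tori in the lens spaces $L(p,1)$, $p\geq 3$ \cite[Theorem 4.8]{Ketover}, see also Li--Wang--Yao \cite{LWY}. All these results assume positive Ricci curvature. For a general metric a min-max limit can be disconnected, and different min-max values may be realized by a single torus together with different collections of minimal spheres. Ketover--Liokumovich--Song produced one minimal surface from a strongly irreducible Heegaard splitting without any curvature assumption \cite{KLS}, but this leaves open how many there are.\\

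Here we remove the curvature assumption for $L(p,1)$, and prove analogous results in genus two and three. Instead of min-max theory we use mean curvature flow, which is unique through cylindrical singularities since these have mean-convex neighborhoods \cite{CHH,HershkovitsWhite}. The flow lets us follow the component that carries the genus, and ignore the spheres that split off from it.

\subsection*{Main results}

All metrics are smooth, and all surfaces are closed, smooth and embedded unless stated otherwise. Our first theorem is a three-dimensional counterpart of the theorem of the three geodesics:

\begin{theorem}[three minimal tori]\label{thm_lens}
For every $p\geq 3$ and every Riemannian metric on $L(p,1)$, there are at least three distinct embedded minimal tori, all of which are Heegaard tori.
\end{theorem}

The number three cannot be improved. For the round metric the embedded minimal tori are quotients of Clifford tori \cite{Brendle_Lawson}, and form a nondegenerate critical manifold $\mathbb{RP}^2$. Perturbing the metric as in \cite{White_space}, by a Morse function on $\mathbb{RP}^2$ with three critical points, and using compactness \cite{ChoiSchoen}, one obtains a metric with exactly three.

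\begin{theorem}[four minimal surfaces]\label{thm_four}\leavevmode
\begin{enumerate}[(i)]
\item Every Riemannian metric on $T^3$ admits at least four distinct minimal Heegaard surfaces of genus three.
\item Let $\Gamma\subset S^3$ be the binary tetrahedral, octahedral or icosahedral group. Then every Riemannian metric on $\Gamma\backslash S^3$ admits at least four distinct minimal Heegaard surfaces of genus two.
\end{enumerate}
\end{theorem}

For flat metrics, minimal surfaces of genus three in $T^3$ are the classical triply periodic minimal surfaces, see \cite{Meeks}. The icosahedral case of (ii) is the Poincar\'e homology sphere.\\

Both theorems use only a few properties of the Heegaard splitting. Let $N$ be a closed, orientable, irreducible three-manifold, and let $F\subset N$ be a Heegaard surface of genus $g\geq 1$. A \emph{compressing curve} is an essential simple closed curve in $F$ that bounds a disk in one of the two handlebodies.

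\begin{definition}[admissible surfaces]\label{def_adm}
We call $F$ admissible if:
\begin{enumerate}[(A)]
\item $\pi_1(N)$ is not a quotient of the fundamental group of any closed connected surface $S$, orientable or not, with $\chi(S)\geq 2-g$.
\item If two simple closed curves in $F$ meet transversely in exactly one point, then at least one of them is not null-homotopic in $N$.
\item For some $k\geq 1$ the isotopy classes of compressing curves can be colored by the vectors $\pm e_1,\ldots,\pm e_k\in\RR^k$, such that curves of opposite colors are never disjoint. Moreover, for each color $e$ there is a compressing disk $D_e$ whose boundary has color $e$, and $D_e\cap D_{e'}=\emptyset$ whenever $e'\neq\pm e$.
\end{enumerate}
\end{definition}

A strongly irreducible splitting satisfies (C) with $k=1$, the color being the side on which the curve bounds. The case $k=2$ is a variant of Bachman's critical surfaces \cite{Bachman}. Theorem \ref{thm_four} is a special case of the following result, in which the action need not be isometric:

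\begin{theorem}[cup-length estimate]\label{thm_cup}
Let $F\subset N$ be admissible of genus $g\geq 2$. Suppose a compact connected Lie group $G$ acts smoothly on $N$, such that the orbit map induces an injection $\pi_1(G)\to\pi_1(N)$. If there are $w_1,\ldots,w_m\in H^1(G;\ZZ_2)$ with $w_1\cdots w_m\neq 0$, then every Riemannian metric on $N$ admits at least $m+1$ distinct minimal surfaces isotopic to $F$.
\end{theorem}

\subsection*{Outline of the proofs}
We evolve a surface isotopic to $F$ for as long as it has a regular component of genus $g$. Condition (B) excludes shrinkers of positive genus, so on this time interval the flow is unique and depends continuously on the initial surface. It may become singular, but we show that curves can be carried past the singularities in a canonical way. If the interval is finite, then an essential thin neck forms, and we record its color. We prove that such a neck cannot open up again. Hence no flow sees two opposite colors, and in a suitable family some flows must continue forever. Interpolating between neck-pinches on the two sides of a surface was used by Chu--Sun to produce singularities of genus one \cite{ChuSun}; in our setting (B) rules out that outcome.\\

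By condition (A), the component of genus $g$ of any such flow subconverges with multiplicity one. If there are only finitely many possible limits, then we show that the way in which a flow is identified with its limit is locally constant among all flows with that limit. This trivializes a covering of the parameter space over each set of such flows, and the Borsuk--Ulam theorem or a cup product bounds the number of these sets from below. We never compare critical values of the total area, which is why minimal spheres do not interfere.

\section{Flow of Heegaard surfaces through singularities}

In this section $F\subset N$ is admissible, and $N$ carries a fixed metric. By a \emph{flow} we mean a unit-regular, cyclic, integral Brakke flow starting at a smooth separating surface. Flows exist by elliptic regularization \cite{Ilmanen_ell}. Unit-regularity and cyclicity pass to weak limits, and convergence is smooth near regular points of the limit \cite{White_reg,White_cyclic,SchulzeWhite}. We write $M_t$ for the time slices of the support, and call a time \emph{regular} if all points of $M_t$ are regular. We will use four known results.

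\begin{enumerate}
\item[(F1)] For each initial surface there is a time $\Tc\in(0,\infty]$, such that on $[0,\Tc)$ the flow is unique and bounds a region, every singularity is modeled on a multiplicity-one sphere or cylinder, and almost every time is regular. If $\Tc<\infty$, then some tangent flow at time $\Tc$ is a smooth multiplicity-one shrinker of positive genus \cite{BamlerKleiner,Brendle_genus,CHH,CHHW,CM,HershkovitsWhite}.
\item[(F2)] On $[0,\Tc)$ the genus of the regular part of $M_t$ is nonincreasing \cite{White_genus}.
\item[(F3)] A nonempty ancient unit-regular, cyclic, integral Brakke flow in $\RR^3$, whose entropy is at most that of the cylinder, is a static plane, a shrinking sphere or cylinder, a translating bowl, or an ancient oval \cite{CHH}.
\item[(F4)] Let $\Sigma_j\subset N$ be connected surfaces with bounded area and genus, and with $\int_{\Sigma_j}|H|^2\to 0$. Then a subsequence converges, in the Hausdorff sense and as varifolds, to a connected smooth embedded minimal surface $S$ with some multiplicity $\ell$. Over the complement of finitely many small disks in $S$, for large $j$ the surface $\Sigma_j$ consists locally of $\ell$ disjoint ordered sheets, which form an $\ell$-fold covering \cite{Ilmanen_sing,Simon}.
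\end{enumerate}
Several of the sources for (F1) are written for $\RR^3$. For closed ambient three-manifolds, see the end of \cite[Section 1.2]{BamlerKleiner} and \cite[Sections 1 and 2]{White_genus}. The proof of (F4) is local: the Gauss--Bonnet theorem bounds $\int|A|^2$, and Simon's decomposition into almost flat disks applies away from the finitely many points where this integral concentrates.

\subsection{Transport of markings}
In this subsection we describe the flow up to the time when the surface gets compressed. Let $M_0$ be isotopic to $F$. We call a time $t<\Tc$ \emph{intact} if the regular part of $M_t$ contains a compact connected subsurface of genus $g$, possibly with boundary. This is an open condition. We set
\begin{equation}
T=T(M_0)=\sup\{t\geq 0 \,:\, \text{all times in $[0,t]$ are intact}\}.
\end{equation}

Fix a point $\ast\in F$, and a wedge of $2g$ circles $Y_0\subset F$ based at $\ast$ whose complement is a disk. Let $\tilde N$ be the universal cover of $N$. A \emph{marking} of a surface $\Sigma$ isotopic to $F$ is a pair $(\iota,\tilde x)$, where $\iota:F\to\Sigma$ is the restriction of a diffeomorphism of $N$ isotopic to the identity, and $\tilde x\in\tilde N$ is a lift of $\iota(\ast)$. We identify two pairs if they are joined by a homotopy of maps $F\to\Sigma$ along which the lift moves continuously. Since $\Sigma$ is aspherical, a marking is determined by $\iota|_{Y_0}$ and $\tilde x$. The markings of $\Sigma$ form a discrete set, and are carried along by isotopies.

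The deck group of $\tilde N$ acts on markings through $\tilde x$. If $g\geq 2$, this action is free. Indeed, the base point traces out a central element of $\pi_1(\Sigma)$ during any homotopy from $\iota$ to itself, and the center is trivial.

Finally, given a finite connected graph $Y$, a \emph{trail} is a continuous family of maps $c_r:Y\to M_r$, $r\in[s,t]$, whose images consist of regular points.

\begin{proposition}[transport]\label{prop_transport}
At every regular time $t<T$, the slice $M_t$ consists of a surface $\Sigma_t$ isotopic to $F$, and possibly some spheres. If $s\leq t<T$ are regular, then $|\Sigma_t|\leq|\Sigma_s|$, and there is an isotopy of $N$ whose final map $\tau$ takes $\Sigma_s$ to $\Sigma_t$, such that:
\begin{enumerate}[(i)]
\item Every map $Y\to\Sigma_s$ is homotopic to the initial map of a trail.
\item If a trail starts with a map $c_s:Y\to\Sigma_s$ that is not null-homotopic in $\Sigma_s$, then $c_t$ maps into $\Sigma_t$ and is homotopic there to $\tau\circ c_s$.
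\item If a trail with $Y=Y_0$, with its base point lifted continuously to $\tilde N$, starts at a marking of $\Sigma_s$, then it ends at the image of this marking under the isotopy.
\end{enumerate}
\end{proposition}

In particular, a marking of $M_0$ canonically determines a marking of each $\Sigma_t$, and this commutes with the action of the deck group.

\begin{proof}
Let $t_0<T$, and let $E$ be a compact connected subsurface of genus $g$ in the regular part of $M_{t_0}$. For $r$ in an interval around $t_0$ it moves smoothly to subsurfaces $E_r\subset M_r$. If $r$ is regular, then $M_r$ has total genus at most $g$ by (F2). Hence one component $\Sigma_r$ is the union of $E_r$ and finitely many disks, and all other components are spheres.

Let $r,r'$ be regular times in this interval, and assume that $\Sigma_r$ is isotopic to $F$. Then $\pi_1(E_r)\to\pi_1(N)$ is onto, so by (A) the subsurface $E_r$ does not lie in a ball. Extend the motion from $E_r$ to $E_{r'}$ to an isotopy of $N$. It takes $\Sigma_r$ to a surface $\Sigma$ that differs from $\Sigma_{r'}$ only in the complementary disks. Make the interiors of the two systems of disks transverse. A curve of intersection that is innermost in $\Sigma_{r'}$ bounds disks $\Delta'\subset\Sigma_{r'}$ and $\Delta\subset\Sigma$, and the sphere $\Delta\cup\Delta'$ bounds a ball. The connected set $\Sigma\setminus\Delta$ contains $E_{r'}$, so it lies outside this ball. We can thus push $\Delta$ across the ball to remove the curve. Once no curves are left, the same move takes each complementary disk of $\Sigma$ to the corresponding one of $\Sigma_{r'}$. This gives an isotopy from $\Sigma$ to $\Sigma_{r'}$ that fixes $E_{r'}$.

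Covering a compact time interval by finitely many such intervals, we see first that all $\Sigma_t$ are isotopic to $F$, and then obtain $\tau$ by composition. For (i), at each regular time of the subdivision we homotope the graph out of the complementary disks, and then let it move with $E_r$. The homotopies can be spread over short time intervals on which the flow is smooth. The trails obtained in this way satisfy (ii) and (iii). Fix one of them, $c^0$, that starts at a marking.

Now let $c$ be any trail as in (ii). If $c_{t_0}(Y)$ lies in the genus $g$ component of the regular part of $M_{t_0}$, we enlarge $E$ to contain it in its interior. Otherwise it is disjoint from $E$, and so $c_r$ is null-homotopic in $M_r$ for all regular $r$ near $t_0$. We make these choices for $c$ and $c^0$ simultaneously, and repeat the construction. In the first case the graph stays essential, so by induction along the subdivision the second case never occurs. We get an isotopy for which (ii) and (iii) hold for both trails. Because of $c^0$, it acts on one marking in the same way as the original isotopy. The two final maps are therefore homotopic as maps $\Sigma_s\to\Sigma_t$, compatibly with lifts. This proves (ii) and (iii).

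Finally, the components of $M_s$ stay disjoint by the avoidance principle. By (i) and (ii), $\Sigma_t$ belongs to the part of the flow that comes from $\Sigma_s$. Hence $|\Sigma_t|\leq|\Sigma_s|$.
\end{proof}

\begin{proposition}[continuity]\label{prop_cont}
If $T<\infty$, then $T<\Tc$. Moreover, let $t<T(M_0)$ be regular, and suppose that $M_0^j\to M_0$ smoothly as marked surfaces. Then for large $j$ the time $t$ is regular for the flow of $M^j_0$, we have $t<T(M^j_0)$, and $\Sigma^j_t\to\Sigma_t$ smoothly as marked surfaces.
\end{proposition}

\begin{proof}
Suppose $T=\Tc<\infty$. By (F1), at regular times shortly before $T$ some small ball contains two simple closed curves in the slice that cross exactly once. They lie on the component of genus $g$, which is isotopic to $F$. This contradicts (B).

By compactness and uniqueness, any flows of $M^j_0$ converge to the flow of $M_0$ on $[0,\Tc)$, smoothly near regular points. So for large $j$ the time $t$ is regular, and every $M^j_r$ with $r\leq t$ has a regular connected subsurface of genus $g$. If $T(M^j_0)\leq t$, then the time $T(M_0^j)$ would be intact by the first assertion, which is impossible. The markings converge since a trail is compact, and can thus be perturbed to a trail of the nearby flows.
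\end{proof}

\subsection{Essential necks}
A regular point $x\in M_t$ is the center of a \emph{$\delta$-neck} if $|H(x)|>1/\delta$, and if in normal coordinates at $x$, rescaled by $|H(x)|$, the slice is regular in the closed ball of radius $1/\delta$ and has $C^{\lfloor 1/\delta\rfloor}$-distance less than $\delta$ from a unit cylinder there. The cross-section through $x$ is the \emph{core}. The neck is \emph{essential} if its core is essential in $M_t$. At a regular time $t<T$, a marking identifies the core of an essential neck with a compressing curve of $F$, so the neck has a color.

We fix $\eps>0$ small enough that the cores of two $\eps$-necks in a slice are disjoint or isotopic, and that at the center of an $\eps$-neck
\begin{equation}\label{eq_growth}
\partial_t|H|=\Delta|H|+\big(|A|^2+\mathrm{Ric}(\nu,\nu)\big)|H|\geq\tfrac12|H|^3.
\end{equation}
We need the following standard consequence of (F3), cf. \cite{CHH}.

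\begin{lemma}[high curvature limits]\label{lem_limits}
Suppose a sequence of flows, possibly rescaled, converges to a flow with a spherical or cylindrical singularity at $X$. Let $X_j\to X$ be regular points. Then $|H(X_j)|\to\infty$, and the time slices through $X_j$, rescaled by $|H(X_j)|$, subconverge smoothly to a round cylinder, a bowl, or a surface diffeomorphic to $S^2$.
\end{lemma}

\begin{proof}
Let $r_j$ be the supremum of all $r$ such that the flow is smooth with $|A|\leq 1/r$ in the backward parabolic ball of radius $r$ at $X_j$. Since $X$ is singular, $r_j\to 0$. Rescaling by $1/r_j$ we get an ancient limit. By Huisken's monotonicity formula its entropy is at most the density at $X$, so (F3) applies. The limit contains the origin and has bounded curvature in the unit backward parabolic ball. Thus it is not yet extinct at time zero, and the convergence is smooth up to that time. By the choice of $r_j$ it is not a plane. All other models have $H\neq 0$, and the lemma follows.
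\end{proof}

\begin{proposition}[formation of necks]\label{prop_formation}
If $T<\infty$, then for every $\delta>0$ there is an essential $\delta$-neck at some regular time $t<T$.
\end{proposition}

\begin{proof}
Suppose not, where we may assume that $\delta$ is small. Since $T<\Tc$, the singular set of $M_T$ is a compact set of spherical and cylindrical singularities. By Lemma \ref{lem_limits} it has a neighborhood $U$ with the following property: for regular $t<T$ close to $T$, every point of $\Sigma_t\cap\bar U$ is the center of a $\delta$-neck, or lies in a disk bounded by the core of a $\delta$-neck. We take $\partial U$ smooth and transverse to $M_T$. Then $M_t\setminus U$ is diffeomorphic to the compact regular subsurface $M_T\setminus U$ for $t$ close to $T$.

As no $\delta$-neck is essential, $\Sigma_t\cap\bar U$ is covered by finitely many disks in $\Sigma_t$, each bounded by a cross-section of a $\delta$-neck within one radius of its center. Let $\Delta$ be one of largest area, and let $\Delta^+$ be the disk obtained by prolonging $\Delta$ along its neck by $100$ radii. We claim that any disk $\Delta'$ of the cover that meets $\Delta^+$ lies in the interior of $\Delta^+$. By maximality $\Delta'$ does not contain $\Delta^+$, so $\partial\Delta'$ meets $\Delta^+$. Since $g\geq 1$, a curve bounds at most one disk in $\Sigma_t$. Hence, if $\partial\Delta'\subset\Delta$, then $\Delta'\subset\Delta$. Otherwise $\partial\Delta'$ is close to a cross-section of the same neck, and $\Delta'$ lies on the same side as $\Delta$. By maximality it then extends at most $10$ radii beyond $\Delta$. This proves the claim.

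Discarding the disks that meet $\Delta^+$ and repeating, we see that every component of $\Sigma_t\cap\bar U$ lies in a disk. In particular, all curves of $\Sigma_t\cap\partial U$ bound disks in $\Sigma_t$. The complement of these disks is connected, has genus $g$, and does not meet $\partial U$, so it must lie outside $U$. Thus $M_T\setminus U$ has a component of genus $g$, and $T$ is intact. This is a contradiction.
\end{proof}

\begin{proposition}[persistence of necks]\label{prop_persistence}
There is a $\delta\in(0,\eps)$, depending only on the metric, such that the following holds. If $s\leq t<T$ are regular times, and $\Sigma_s$ has an essential $\delta$-neck with core $c$, then $\Sigma_t$ has an $\eps$-neck whose core is homotopic to $\tau(c)$.
\end{proposition}

\begin{proof}
Let $x(r)$ be the trajectory of the center of the neck under the normal motion, and put $h(r)=|H(x(r),r)|$. Let $r_\ast$ be the supremum of all $r\leq t$ up to which $x$ exists and remains the center of an $\eps$-neck. Integrating \eqref{eq_growth} gives
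\begin{equation}\label{eq_travel}
r_\ast-s\leq h(s)^{-2},\qquad \int_s^{r_\ast}h(r)\,dr\leq 2h(s)^{-1}.
\end{equation}
The cores form a trail, so by Proposition \ref{prop_transport} they are essential at all regular times before $r_\ast$.

If $h(r)\to\infty$ as $r\to r_\ast$, then the cores shrink to a singular point of $M_{r_\ast}$. But $r_\ast$ is intact, so at regular times close to $r_\ast$ the core is disjoint from a connected subsurface of genus $g$, and thus inessential. Hence $h$ is bounded. By unit-regularity $(x(r_\ast),r_\ast)$ is then a regular point, and it is the center of a $2\eps$-neck. We claim that for $\delta$ small it is the center of an $\eps$-neck. This forces $r_\ast=t$, and the assertion then follows from Proposition \ref{prop_transport}.

Suppose the claim fails for a sequence of flows with $\delta_j\to 0$. We center them at $(x(s),s)$ and rescale by $h(s)$. The initial slices converge smoothly to the unit cylinder. By pseudolocality \cite{INS} and uniqueness for flows of bounded curvature \cite{ChenYin}, the flows converge to the shrinking cylinder, smoothly on the time interval $[0,\frac12)$. By \eqref{eq_travel}, the points $X_j$ that correspond to $(x(r_\ast),r_\ast)$ subconverge to a point $X$ in its support.

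If $X$ is regular, then $X_j$ is the center of an $\eps$-neck for large $j$, contrary to our assumption. So $X$ is singular, and Lemma \ref{lem_limits} applies. For the same reason the limit it provides is not a cylinder, so it is simply connected. Thus, for large $j$, the core at time $r_\ast$ is null-homotopic in the regular part of $M_{r_\ast}$. The same is then true at regular times slightly before $r_\ast$, which is a contradiction.
\end{proof}

From now on $\delta$ is this constant. Consider a continuous family $\{M^q_0\}_{q\in Q}$ of marked surfaces isotopic to $F$. For each color $e$, let $\DD_e$ be the set of all $q\in Q$ whose flow has an essential $\delta$-neck of color $e$ at some regular time in $[0,T(M_0^q))$. Put $\DD=\bigcup_e\DD_e$.

\begin{corollary}[coloring of parameters]\label{cor_color}
The sets $\DD_e$ are open and satisfy $\DD_e\cap\DD_{-e}=\emptyset$. If $q\notin\DD$, then $T(M^q_0)=\infty$.
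\end{corollary}

\begin{proof}
Openness follows from Proposition \ref{prop_cont}, and the last assertion from Proposition \ref{prop_formation}. If $q\in\DD_e\cap\DD_{-e}$, then by Proposition \ref{prop_persistence} there are $\eps$-necks of colors $e$ and $-e$ in a single regular slice. Their cores are disjoint up to isotopy, which contradicts (C).
\end{proof}

\subsection{Convergence to minimal surfaces}
It remains to study the flows that are never compressed.

\begin{proposition}[limit markings]\label{prop_limit}
Suppose $N$ contains only finitely many minimal surfaces isotopic to $F$, say $S_1,\ldots,S_n$. Then for every $q\in Q\setminus\DD$ the surfaces $\Sigma^q_t$ converge smoothly to some $S_i$ as $t\to\infty$, and hence induce a marking of $S_i$. This limit marking is locally constant on the set
\begin{equation}
A_i=\{q\in Q\setminus\DD\,:\,\Sigma^q_t\to S_i\}.
\end{equation}
\end{proposition}

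\begin{proof}
Let $q\notin\DD$. By Brakke's inequality there are regular times $t_j\to\infty$ with $\int_{\Sigma_{t_j}}|H|^2\to 0$. Let $S$ and $\ell$ be given by (F4).

\begin{claim}[multiplicity one]
$S$ is two-sided and $\ell=1$.
\end{claim}

\begin{proof}
For large $j$ the Heegaard surface $\Sigma_{t_j}$ lies in a tubular neighborhood of $S$. So $\pi_1(S)\to\pi_1(N)$ is onto, and (A) gives
\begin{equation}\label{eq_chi}
\chi(S)\leq 1-g.
\end{equation}
Let $S'$ be the complement of the small disks from (F4). If $S$ is two-sided, then the sheets are globally ordered, so $\Sigma_{t_j}$ contains $\ell$ disjoint copies of $S'$. Hence $\ell\cdot\mathrm{genus}(S)\leq g$, and \eqref{eq_chi} forces $\ell=1$.

If $S$ is one-sided, then the order of the sheets is reversed exactly along the orientation reversing loops. Since $\Sigma_{t_j}$ is orientable, it contains a copy $E$ of the orientation cover of $S'$. This has genus $1-\chi(S)\geq g$. So $\Sigma_{t_j}\setminus E$ consists of disks, and $\pi_1(E)\to\pi_1(N)$ is onto. But loops in $E$ have even intersection number with $S$, whereas an orientation reversing loop in $S$ has odd intersection number with $S$. This is a contradiction.
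\end{proof}

By the claim and the local regularity theorem \cite{White_reg}, the flows starting at $\Sigma_{t_j}$ converge to the static flow $S$, smoothly at positive times. After increasing the $t_j$ slightly we thus have $\Sigma_{t_j}\to S$ smoothly. In particular, $S=S_i$ for some $i$.

Let $\UU$ be a small closed $C^3$-ball of normal graphs over $S_i$ that contains no other minimal surface. There is an open neighborhood $\VV\subset\UU$ of $S_i$ in the smooth topology, such that
\begin{equation}\label{eq_trap}
\text{a smooth flow starting in $\VV$ stays in $\UU$ while its area is $\geq|S_i|$.}
\end{equation}
Otherwise, we would find flows whose initial surfaces converge to $S_i$, and which first reach $\partial\UU$ at times $s_j$, with area at least $|S_i|$. Then $s_j\to\infty$ and $\int_0^{s_j}\!\int|H|^2\to 0$. By interior estimates, their slices at time $s_j$ would subconverge smoothly to a minimal surface in $\partial\UU$, which does not exist.

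Since $|\Sigma^q_t|$ is nonincreasing, it is always at least $|S_i|$. As $\UU$ can be taken arbitrarily small, \eqref{eq_trap} shows that $\Sigma^q_t\to S_i$. Now fix a regular time $t$ with $\Sigma^q_t\in\VV$, and let $q'\in A_i$ be close to $q$. By Proposition \ref{prop_cont} we have $\Sigma^{q'}_t\in\VV$, and the markings of $\Sigma^q_t$ and $\Sigma^{q'}_t$ project to the same marking of $S_i$. Since $q'\in A_i$, the area of its genus $g$ component also stays at least $|S_i|$. By \eqref{eq_trap} both surfaces remain graphs over $S_i$ forever, so their limit markings agree.
\end{proof}

\section{Existence of multiple minimal surfaces}

We may assume throughout that there are only finitely many minimal surfaces $S_1,\ldots,S_n$ isotopic to $F$, so that Proposition \ref{prop_limit} applies. We will use the elementary fact that a continuous section of a covering of a manifold, defined over an arbitrary subset, extends to an open neighborhood of that subset.

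\subsection{Proof of the three tori theorem}
We begin with Theorem \ref{thm_lens}, in the following form:

\begin{theorem*}[three minimal tori]
If $N=L(p,1)$ with $p\geq 3$, and $F$ is a Heegaard torus, then $n\geq 3$.
\end{theorem*}

\begin{proof}
The torus $F$ is admissible. Indeed, (A) holds since $\ZZ_p$ is not a quotient of $\pi_1(S^2)$ or $\pi_1(\mathbb{RP}^2)$, and (B) holds since two curves that cross once generate $\pi_1(F)$. The meridians of the two solid tori have intersection number $\pm p$, so (C) holds with the two sides as colors $\pm 1$.

Let $\pi:L(p,1)\to S^2$ be the Hopf fibration. For $v\in S^2$, the preimage of the hemisphere centered at $v$ is a solid torus, whose boundary is a Heegaard torus. Write it as $\{r\leq 1\}$ in polar coordinates of the round metric around $\pi^{-1}(v)$, with $r$ normalized accordingly. The tube of small radius $\sigma$ around $\pi^{-1}(v)$ with respect to the given metric is a radial graph $\{r=\rho_v\}$. We choose $\sigma$ so small that all these tubes contain $\delta$-necks. On $Q=S^2\times[-1,1]$ we define
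\begin{equation}
M_0^{(v,b)}=\{r=1-b+b\rho_v\}\quad\text{for } b\geq 0,\qquad M_0^{(v,b)}=M_0^{(-v,-b)}\quad\text{for } b\leq 0.
\end{equation}
The two definitions agree at $b=0$. Call the side that contains $\pi^{-1}(v)$ positive. Since $Q$ is simply connected, we can mark this family continuously, such that the positive side has color $+1$.

The parameters $q$ and $-q$ describe the same flow, with the two sides exchanged. Thus $\DD_{-1}=-\DD_{+1}$. By Corollary \ref{cor_color}, the function $f_0:\DD\to\{\pm1\}$ that equals $\pm 1$ on $\DD_{\pm 1}$ is well defined, continuous and odd. By the choice of $\sigma$ we have $S^2\times\{\pm1\}\subset\DD_{\pm 1}$.

Choose a side of each $S_i$. For $q\in A_i$ put $f_i(q)=1$ if the limit marking takes the positive side to the chosen side, and $f_i(q)=-1$ otherwise. The set $A_i$ is symmetric, $f_i$ is odd, and by Proposition \ref{prop_limit} it is locally constant. In other words, it defines a section of $Q\to Q/\{\pm1\}$ over the image of $A_i$. So it extends to a continuous odd function on a symmetric open neighborhood $O_i$ of $A_i$, which we take disjoint from $\partial Q$.

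Let $\psi_0,\ldots,\psi_n$ be an even partition of unity subordinate to the cover $\DD,O_1,\ldots,O_n$ of $Q$. Then
\begin{equation}
(\psi_0f_0,\ldots,\psi_nf_n):Q\to\RR^{n+1}\setminus\{0\}
\end{equation}
is continuous and odd, and it is constant on each boundary sphere. Collapsing these spheres to points, we get an odd map $S^3\to\RR^{n+1}\setminus\{0\}$. The Borsuk--Ulam theorem yields $n\geq 3$.
\end{proof}

\subsection{Proof of the cup-length estimate}
In higher genus the lift of the base point takes over the role of the side.

\begin{proof}[Proof of Theorem \ref{thm_cup}]
For each color $e$ choose a neighborhood $U_e$ of $D_e$ with cylindrical coordinates $(r,\vartheta,z)$, $r<2$, $|z|<1$, in which $F\cap U_e=\{r=1\}$ and $D_e=\{r\leq 1,z=0\}$. We arrange that $U_e\cap U_{e'}=\emptyset$ for $e'\neq\pm e$. Let $\zeta:\RR\to[0,1]$ be a smooth function, supported in $(-\frac12,\frac12)$ and equal to $1$ near $0$.

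For $\gamma\in G$, consider the tube of small radius $\sigma$ around the axis of $U_e$ with respect to the metric pulled back by $\gamma$. For $|z|\leq\frac12$ it is a radial graph $\{r=\rho_{e,\gamma}(\vartheta,z)\}$. Given $b\in[-1,1]^k$, let $F_{\gamma,b}$ be obtained from $F$ by replacing $\{r=1\}$ in $U_e$ with
\begin{equation}
\big\{r=1-(b\cdot e)\,\zeta(z)\,(1-\rho_{e,\gamma})\big\},
\end{equation}
for all colors $e$ with $b\cdot e>0$. No two of these colors are opposite, so the modifications have disjoint supports. We set
\begin{equation}
Q=G\times[-1,1]^k,\qquad M_0^{(\gamma,b)}=\gamma(F_{\gamma,b}).
\end{equation}

The action of $G$ lifts to an action of its universal cover $\tilde G$ on $\tilde N$. This marks our family over $\tilde Q=\tilde G\times[-1,1]^k$. A deck transformation of $\tilde Q\to Q$ changes the marking by its image under $\pi_1(G)\to\pi_1(N)$. Colors do not depend on the lift of the base point, so the sets $\DD_e$ and $A_i$ descend to $Q$. Since $G$ is compact, we can choose $\sigma$ so small that
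\begin{equation}\label{eq_boundary}
b\cdot e=1\quad\Rightarrow\quad(\gamma,b)\in\DD_e.
\end{equation}

We use cohomology with $\ZZ_2$ coefficients. Let $\{\psi_e\}$ be a partition of unity on $\DD$ subordinate to $\{\DD_e\}$. By Corollary \ref{cor_color}, the map $\Phi=\sum_e\psi_e e$ takes values in $\RR^k\setminus\{0\}$. Every $(\gamma,b)\in\partial Q$ satisfies $b\cdot e=1$ for some $e$. By \eqref{eq_boundary} it then lies in $\DD\setminus\DD_{-e}$, so $\Phi(\gamma,b)\cdot e\geq 0$. Hence the segment from $\Phi(\gamma,b)$ to $b$ avoids the origin, and $\Phi|_{\partial Q}$ is homotopic to the projection $(\gamma,b)\mapsto b$. Pulling back the generator of $\tilde H^{k-1}(\RR^k\setminus\{0\})$ and applying the coboundary map, we obtain a class
\begin{equation}
\theta\in H^k(Q,\DD),
\end{equation}
whose restriction $u\in H^k(Q,\partial Q)$ is the pullback of the relative fundamental class of the cube.

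Next, on the preimage of $A_i$ in $\tilde Q$ the limit marking is locally constant and $\pi_1(G)$-equivariant. Since $g\geq 2$ and $\pi_1(G)$ injects into $\pi_1(N)$, the action on markings of $S_i$ is free. Choosing one marking in each orbit therefore defines a continuous section of $\tilde Q\to Q$ over $A_i$. It extends to an open neighborhood $O_i$ of $A_i$. As $\tilde Q$ is simply connected, every class in $H^1(Q)$ vanishes on $O_i$.

Suppose now that $n\leq m$, and put $O_i=\emptyset$ for $n<i\leq m$. Each $w_i$ lifts to a class $\bar w_i\in H^1(Q,O_i)$. Since the open sets $\DD,O_1,\ldots,O_m$ cover $Q$, we get
\begin{equation}
\theta\,\bar w_1\cdots\bar w_m\in H^{k+m}(Q,Q)=0.
\end{equation}
But this product restricts to $u\,w_1\cdots w_m\in H^{k+m}(Q,\partial Q)$, which is nonzero by the K\"unneth formula. Hence $n\geq m+1$.
\end{proof}

\subsection{Proof of the four surfaces theorem}
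Let $V\subset T^3=\RR^3/\ZZ^3$ be a regular neighborhood of the three coordinate circles through the origin. Let $W$ be the closure of its complement, and let $F=\partial V$. Lee showed that this Heegaard surface is critical \cite{Lee}. We give a short proof of the version we need.

\begin{lemma}[three-torus]\label{lem_torus}
The Heegaard surface $F\subset T^3$ is admissible.
\end{lemma}

\begin{proof}
A surface with $\chi\geq-1$ has first Betti number at most two, which gives (A). We now use $\ZZ_2$ coefficients. Both $H_1(V)$ and $H_1(W)$ map isomorphically to $H_1(T^3)$. So the maps from $H_1(F)$ to these three spaces have a common kernel $L$, on which the intersection form vanishes. This gives (B). It follows that no compressing curve bounds on both sides, since the resulting sphere would bound a ball containing a piece of $F$ of positive genus.

To each compressing curve $c$ we assign a class $\lambda(c)\in L\setminus\{0\}$. If $c$ is nonseparating, this is its homology class. Otherwise $c$ bounds a unique punctured torus $P\subset F$, and its disk cuts off a solid torus with a meridian $c'\subset P$. We then put $\lambda(c)=[c']$, which is the only nonzero element of $L\cap H_1(P)$.

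We claim that $\lambda(c)=\lambda(d)$ whenever $c$ and $d$ are disjoint and bound disks $D\subset V$ and $E\subset W$. Suppose first that $c$ is separating. If $d\subset P$, then $d$ is not parallel to $c$, so $[d]$ is a nonzero element of $L\cap H_1(P)$ and we are done. Otherwise we replace $c$ by $c'$. Treating $d$ in the same way, we may assume that both curves are nonseparating. Choose properly embedded surfaces $D'\subset W$ and $E'\subset V$ with boundaries $c$ and $d$, transverse to $E$ and $D$. The cycles $D\cup D'$ and $E\cup E'$ meet in closed curves that lie in the disks $D$ and $E$. Hence their Poincar\'e duals $\alpha,\beta\in H^1(T^3)$ satisfy $\alpha\beta=0$. Their restrictions to $F$ are dual to $[c]$ and $[d]$, so they are nonzero. Since $H^\ast(T^3)$ is an exterior algebra, we get $\alpha=\beta$, which proves the claim.

For $i=1,2$ consider the disks $D_i=V\cap\{x_i=\frac12\}$ and $E_i=W\cap\{x_i=0\}$. By the claim $\lambda(\partial D_i)=\lambda(\partial E_i)=:\lambda_i$, and clearly $\lambda_1\neq\lambda_2$. We color the compressing curves as follows:
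\begin{equation}
\begin{array}{c|cc}
 & \lambda(c)=\lambda_1 & \lambda(c)\neq\lambda_1\\ \hline
c\text{ bounds in }V & e_1 & e_2\\
c\text{ bounds in }W & -e_2 & -e_1
\end{array}
\end{equation}
By the claim, curves of opposite colors intersect. The disks $D_1,D_2,E_2,E_1$ have the colors $e_1,e_2,-e_1,-e_2$, and cyclically consecutive ones are disjoint. This proves (C).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_four}]
For (i), let $G=T^3$ act on itself by translations. The orbit map is an isomorphism on $\pi_1$, and the three coordinate classes have nonzero product. So the assertion follows from Lemma \ref{lem_torus} and Theorem \ref{thm_cup}.

For (ii), the manifold $N=\Gamma\backslash S^3$ is irreducible, and is Seifert fibered over $S^2$ with three exceptional fibers. It thus has a Heegaard surface $F$ of genus two. The commutator subgroup of $\Gamma$ contains the quaternion group, so $\Gamma$ is not metabelian. Since surfaces with $\chi\geq 0$ have metabelian fundamental groups, (A) holds. If (B) failed, then $\Gamma$ would be a quotient of $\ZZ^2$, so (B) holds too. As above, it follows that no compressing curve bounds on both sides. In genus two this implies that the splitting is strongly irreducible \cite{Thompson}, which gives (C) with $k=1$.

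Finally, since $-1\in\Gamma$, right multiplication defines an action of $G=S^3/\{\pm1\}\cong\mathbb{RP}^3$ on $N$. The orbit map sends the generator of $\pi_1(G)=\ZZ_2$ to $-1\in\Gamma$, and the generator $w\in H^1(G;\ZZ_2)$ satisfies $w^3\neq 0$. Hence Theorem \ref{thm_cup} provides four minimal surfaces isotopic to $F$.
\end{proof}

\end{document}
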